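\documentclass[reqno,openany]{amsbook}
\usepackage{amsmath,amssymb}
\renewcommand{\thechapter}{\Roman{chapter}}
\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{main}{Theorem}
\numberwithin{equation}{chapter}
\renewcommand{\qedsymbol}{$\Diamond$}
\newcommand{\A}{\mathcal A}\newcommand{\B}{\mathcal B}\newcommand{\C}{\mathcal C}
\renewcommand{\H}{\mathcal H}\newcommand{\N}{\mathcal N}\renewcommand{\P}{\mathcal P}
\newcommand{\U}{\mathcal U}\newcommand{\W}{\mathcal W}
\newcommand{\IN}{\mathbb N}\newcommand{\IZ}{\mathbb Z}\newcommand{\IQ}{\mathbb Q}
\newcommand{\IR}{\mathbb R}\newcommand{\IC}{\mathbb C}
\newcommand{\SO}{\operatorname{SO}}\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Ad}{\operatorname{Ad}}\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\hf}{\tfrac12}\newcommand{\irr}{\rho_{\mathrm{irr}}}

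\begin{document}

\begin{center}
{\LARGE\bf Classification of Conformal Field Theories\\[.5ex] with Central Charge One}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\chapter*{Introduction}

Let $\B$ be a unitary two--dimensional conformal field theory with central charges $c=\bar c=1$, a unique vacuum, discrete spectrum and a modular invariant partition function. The known examples are few. The free boson on a circle of radius $r$ gives one family, and its quotient by the reflection of the circle gives another. At the self--dual radius $r=1$ the boson is the level 1 Wess--Zumino--Witten model of $\SU_2$, which may also be divided by the rotation group of the tetrahedron, the octahedron or the icosahedron.

This list was drawn up in 1988 by Ginsparg \cite{Gi}, see also \cite{DVV}, and has been conjectured to be complete ever since. Kiritsis \cite{Ki} found the partition functions of the \emph{rational} theories. Kawahigashi and Longo \cite{KL} classified the two--dimensional conformal nets with $c<1$. Carpi \cite{Ca} and Xu \cite{X2} classified the chiral nets with $c=1$ under a condition on their spectrum, and the rational chiral algebras have recently been classified as vertex operator algebras \cite{GR,CGG,SX}. The results at $c=1$ thus assume rationality or concern one chiral half. Most of Ginsparg's theories are irrational, however, and no list of chiral algebras can exclude a further irrational theory whose only holomorphic fields are those built from the stress tensor.

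We prove the conjecture here, for conformal nets, without assuming rationality. We show in addition that the partition function determines the theory up to isomorphism.

We use bounded intertwiners and discontinuous loops as in Toledano Laredo's computation of fusion rules for $L\mathrm{Spin}_{2n}$ \cite{TL}, which builds on Wassermann's for $L\SU_n$ \cite{Wa}. That computation has three stages. Representations are treated as bimodules over local factors, and primary fields as bounded intertwiners. The matrix of fusion with one generating representation is then diagonalised by characters, and a Perron--Frobenius argument turns positivity into an exact answer. The remaining representations are reached through discontinuous loops, that is by fusing with simple currents. Our proof has loosely analogous stages, with the degenerate Virasoro representation of weight $\frac14$ as generator. Each meets a new difficulty.
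\begin{enumerate}
\item Most sectors have infinite dimension, and we obtain bounded intertwiners only for the degenerate fields. These determine a closed subgroup $\Gamma\subset\SO_4$, which at this stage might be all of $\SO_4$.
\item The fusion matrix acts on a continuum of weights, so the Perron--Frobenius theorem does not apply. We rely on Cohen's idempotent theorem, used as in Meyer's work on Poisson formulae \cite{Me}.
\item The theory may have infinite index over its degenerate part, and the required simple current has to be extended by hand.
\end{enumerate}

\section{Outline of contents}

\subsection{Theories and their degenerate fields}
By a \emph{net} we mean a local conformal net on two--dimensional Minkowski space, in the sense of \cite{KL}, with both central charges equal to 1. A \emph{theory} is a net whose partition function
\[
Z(\tau)=\operatorname{Tr}q^{L_0-1/24}\,\bar q^{\,\bar L_0-1/24},\qquad q=e^{2\pi i\tau},
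\]
converges absolutely and is invariant under $\mathrm{SL}_2(\IZ)$.

We describe a point $k\in\IR^2$ either by $(x,y)$ or by $[n,w]$, where $x=n+w$ and $y=n-w$. Set
\[
\langle k,k'\rangle=\hf(xx'-yy')=nw'+wn',\qquad Q(k)=\hf\langle k,k\rangle=nw .
\]
The even self--dual lattices are $\Lambda_r=\{[n,w]\mid n\in r^{-1}\IZ,\ w\in r\IZ\}$, $r>0$. The circle theory $\C_r\cong\C_{1/r}$ is the net attached to $\Lambda_r$, and has partition function
\[
Z_r=|\eta|^{-2}\sum_{k\in\Lambda_r}q^{x^2/4}\bar q^{\,y^2/4}.
\]
The group $\SO_4$ acts on $\W=\C_1$. In chapter I we show that the degenerate fields of any theory generate a fixed point net $\W^\Gamma$.

\subsection{The partition function}
The series $|\eta|^2Z$ defines a signed measure $\rho$ on $\IR^2$ which is its own Fourier transform. Fusion with the representation of weight $\frac14$ sends $x$ to $x\pm1$ (compare \cite{Re,RT}). Its eigenvalues are $2\cos\pi x$, and their modulus reaches the quantum dimension 2 exactly at the degenerate weights. These are the only places where $\rho$ can be negative. Hence $\sin^2(\pi x)\sin^2(\pi y)\rho$ is positive, while its Fourier transform, being obtained from $\rho$ by fusion, still has quantised masses. In chapter II we deduce that $Z$ is a finite linear combination of the $Z_r$. In chapter III this determines $\Gamma$, and then the theory.

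\subsection{Statement of main results}
Let $\Gamma$ be a finite group of automorphisms of a theory $\C$. An \emph{orbifold} of $\C$ by $\Gamma$ is a local extension of $\C^\Gamma$ of index $|\Gamma|$ by twisted sectors: apart from the vacuum, it contains no sector of $\C^\Gamma$ which occurs in $\C$.

\begin{main}
Every theory is isomorphic to exactly one of the following.
\begin{enumerate}
\item[(i)] The circle theory $\C_r$, $r\geq1$, with $Z=Z_r$.
\item[(ii)] The orbifold of $\C_r$, $r>1$, by the reflection, with $Z=\hf(Z_r+2Z_2-Z_1)$.
\item[(iii)] The orbifold of $\C_1$ by the tetrahedral, octahedral or icosahedral subgroup of the diagonal $\SO_3\subset\SO_4$, with $Z=\hf(Z_2+Z_3+Z_m-Z_1)$ and $m=3,4,5$ respectively.
\end{enumerate}
Two theories with the same partition function are isomorphic.
\end{main}

The value $r=1$ is omitted from (ii) because it gives $Z_2$.

\chapter{Degenerate primary fields}

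After fixing notation, we realise primary fields of finite dimension as bounded intertwiners. We apply this first to nets containing two currents, and then to the degenerate fields of an arbitrary theory. The results of this chapter are two--dimensional forms of known ones.

\section{Conformal nets}

We use the following standard facts \cite{BGL,KL}. A net $\B$, with Hilbert space $\H$ and vacuum $\Omega$, extends to the Einstein cylinder, and $L_0-\bar L_0$ has integer spectrum. Write $\B(I)$ for the algebra of the double cone over an interval $I$ of the time--zero circle. It is a type III factor, $\Omega$ is cyclic and separating for it, and $\B(I)'=\B(I^c)$. Every conformal subnet is the range of a conditional expectation preserving the vacuum. Representations are locally normal, and may be localised in any interval. Connes fusion $\boxtimes$ then becomes composition of endomorphisms.

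The two stress tensors generate a subnet $\A=\mathrm{Vir}_1\otimes\mathrm{Vir}_1$, and all our subnets will contain it. Since $\A$ is strongly additive \cite{X2}, an element of $\B(I)$ commuting with $\A(I)$ commutes with the conformal group. Thus
\begin{equation}\label{irred}
\A(I)'\cap\B(I)=\IC .
\end{equation}
By covariance, a unitary which intertwines $\A$ and a single local algebra is an isomorphism of nets.

For $x\geq0$ let $\H_x$ be the irreducible Virasoro representation with $c=1$ and lowest weight $x^2/4$. It is \emph{degenerate} if $x\in\IN=\{0,1,\dots\}$. Its character is then $(q^{x^2/4}-q^{(x+2)^2/4})/\eta$, and otherwise $q^{x^2/4}/\eta$. For a theory,
\[
\H=\bigoplus N(x,y)\,\H_x\otimes\H_y ,
\]
with finitely many summands in each bounded region, all satisfying $Q(x,y)\in\IZ$.

\section{Bounded intertwiners}

Let $\N\subset\B$ be a strongly additive subnet with vacuum space $\H_\N$, and $\sigma$ a representation of $\N$ localised in $I$. Set
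\[
K_\sigma=\{\psi\in\B(I)\mid\psi a=\sigma(a)\psi\text{ for all }a\in\N(I)\}.
\]
By \eqref{irred}, $\psi^*\chi$ is a scalar for $\psi,\chi\in K_\sigma$, so $K_\sigma$ is a Hilbert space.

\begin{lemma}\label{bounded}
If $\sigma$ is irreducible of finite dimension $d$, restriction to $\H_\N$ is a bijection from $K_\sigma$ onto the space of intertwiners from $\sigma$ to $\H$.
\end{lemma}
\begin{proof}
The restriction of $\psi$ intertwines $\N(I)$ and $\N(I^c)$, hence $\N$. It determines $\psi$ because $\Omega$ is separating.

Conversely, let $v$ be an isometric intertwiner. For $b\in\B(I^c)$, the operator $v^*bv$ lies in $\sigma(\N(I))'$, which contains $\N(I^c)$ with index $d^2$. Composing with the expectation of this inclusion gives a normal expectation $\B(I^c)\to\N(I^c)$. By \eqref{irred} there is only one such, namely the vacuum--preserving expectation $E$. The Pimsner--Popa inequality gives $v^*b^*bv\leq d^2E(b^*b)$, so $\psi b\Omega=bv\Omega$ defines a bounded operator. By Haag duality it lies in $\B(I)$. It restricts to $v$, and $\psi a=\sigma(a)\psi$ because the two sides agree on $\Omega$.
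\end{proof}

\section{Currents and discontinuous loops}

Let $\U\supset\A$ be the net generated by a left and a right $\mathrm U(1)$ current. It is strongly additive \cite{BSM}. Conjugation by discontinuous loops gives localised automorphisms $F_k$, $k\in\IR^2$, with lowest weights $(x^2/4,y^2/4)$. They satisfy $F_k\boxtimes F_{k'}=F_{k+k'}$, with monodromy $e^{2\pi i\langle k,k'\rangle}$ \cite{BMT}. We call $k$ the \emph{charge}.

\begin{lemma}\label{svn}
Every representation of $\U$ is a direct integral of the $F_k$. A representation of one chiral current $J$ twisted by $J\to-J$ contains only $\H_x$ with $x\in\hf+\IN$.
\end{lemma}
\begin{proof}
The local Weyl operators represent the Heisenberg group of periodic, respectively antiperiodic, functions. The Virasoro algebra implements rotations, with positive energy by \cite{We}. The zero modes, if present, are central and may be diagonalised. By the Stone--von Neumann theorem \cite[\S9.5]{PS}, the other modes act by a multiple of the Fock representation. The Virasoro algebra is affiliated with the von Neumann algebra of the current, and is therefore given by the Sugawara formula. In the twisted case its character is, by Gauss' identity,
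\[
q^{\frac1{16}-\frac1{24}}\prod_{n\geq1}(1-q^{n-\frac12})^{-1}=\eta^{-1}\sum_{x\in\frac12+\IN}q^{x^2/4}.\qedhere
\]
\end{proof}

These representations are studied in detail in \cite{MS}. If $L\subset\IR^2$ is a discrete subgroup with $Q(L)\subset\IZ$, the vertex operator construction gives a net $\C_L$ on $\bigoplus_{k\in L}F_k$. In particular $\C_r=\C_{\Lambda_r}$. The following converse goes back to \cite{BMT}; see \cite{AGT} for two dimensions.

\begin{proposition}\label{lattice}
A net containing $\U$ whose set of charges is discrete is isomorphic to some $\C_L$.
\end{proposition}
\begin{proof}
Let $L$ be the set of charges. By lemma \ref{bounded}, each $F_k$, $k\in L$, is implemented by an isometry $u_k\in\B(I)$. Since $F_k$ is an automorphism, \eqref{irred} shows that $u_k$ is unitary and unique up to a phase. Hence $L$ is a group and each charge occurs once. Integrality of the spin gives $Q(L)\subset\IZ$. The net is the crossed product of $\U$ by $L$, twisted by the cocycle of the $u_k$. Locality fixes the commutator of this cocycle, and on a free abelian group the commutator determines the cocycle up to a coboundary.
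\end{proof}

\section{The degenerate subnet}

The net $\W=\C_1$ contains two commuting copies of the level 1 net of $L\SU_2$. The constant loops give an action of $G=(\SU_2\times\SU_2)/(-1,-1)=\SO_4$, and $\W^G=\A$ \cite{Re}. If $V_x$ is the irreducible $\SU_2$--module of dimension $x+1$, the vacuum space of $\W$ is
\[
\bigoplus_{x,y\in\IN,\ x\equiv y\ (2)}V_x\otimes V_y\otimes\H_x\otimes\H_y .
\]
We identify the maximal torus with $T=\IR^2/\Lambda_1$, where $v$ acts on the charge $k$ by $e^{2\pi i\langle v,k\rangle}$. Then $\W^T=\U$. The element $v=[n,w]$ rotates $\IR^4$ through the angles $2\pi n$ and $2\pi w$. Its components in the two copies of $\SU_2$ have eigenvalues $e^{\pm\pi ix}$ and $e^{\pm\pi iy}$.

Compare the next result with \cite{CDR,Ca}.

\begin{proposition}\label{degenerate}
Let $\B$ be a theory. There are a closed subgroup $\Gamma\subset G$ and a subnet $\B_0\cong\W^\Gamma$ whose vacuum space is the sum of all $\H_x\otimes\H_y\subset\H$ with $x,y\in\IN$.
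\end{proposition}
\begin{proof}
Each finite--dimensional $G$--module $V$ is realised by a Hilbert space of isometries in $\W(I)$ with support 1. This induces an endomorphism $\sigma_V$ of $\A$ of dimension $\dim V$, and $V\mapsto\sigma_V$ is a fully faithful symmetric tensor functor \cite{DR}. The sectors obtained are the $\H_x\otimes\H_y$ with $x,y\in\IN$ and integer spin.

Consider the $*$--functor $V\mapsto K_V=K_{\sigma_V}\subset\B(I)$. It sends the trivial module to $\IC$. Multiplication gives natural associative isometries $K_V\otimes K_{V'}\to K_{V\otimes V'}$. The adjoint of left multiplication by $\psi$ is left multiplication by $\psi^*$, and so commutes with right multiplications. By the duality theorem of \cite{PR,Ne}, a functor with these properties is unitarily and monoidally isomorphic to $V\mapsto(R\otimes V)^G$, for an ergodic action of $G$ on a unital C$^*$--algebra $R$.

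By locality of $\B$, the statistics operator sends $\psi\chi$ to $\chi\psi$ for $\psi\in K_V$ and $\chi\in K_{V'}$. This operator is the image of the flip of $V\otimes V'$, so $R$ is commutative. Hence $R=C(G/\Gamma)$ for a closed subgroup $\Gamma$, and we obtain natural multiplicative unitaries $K_V\to V^\Gamma\subset\W(I)$, say $\psi\mapsto\psi'$.

The elements $\psi^*a$, $a\in\A(I)$, span a $*$--algebra, since each $\sigma_V$ has a conjugate. Let $\B_0(I)$ be its weak closure. Its product, involution and vacuum state are determined by the functor. Thus $\psi^*a\mapsto\psi'^*a$ extends to a spatial isomorphism $\B_0(I)\cong\W^\Gamma(I)$ intertwining $\A$. The vacuum space is as stated by lemma \ref{bounded}.
\end{proof}

\chapter{The partition function}

We show that the partition function of a theory is a finite combination of those of circle theories. Modular invariance is first restated as a Poisson formula, in the spirit of \cite{HMR}. Two applications of Cohen's theorem then show that the spectrum lies on finitely many lattices, which we identify in section 4.

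\section{The spectral measure}

Area on $\IR^2$ is measured by $dn\,dw$, and the Fourier transform has kernel $e^{-2\pi i\langle k,k'\rangle}$. For a measure $\mu$ we write $\mu(k)$ for $\mu(\{k\})$, and $\mu^\natural$ for its average over the four sign changes of $x$ and $y$. We call $\mu$ \emph{translation bounded} if $|\mu|$ is uniformly bounded on unit discs. The counting measure of a set $S$ is $\delta_S$.

Let $e_x=\hf(\delta_x+\delta_{-x})$ if $x\notin\IN$, and $e_x=\hf(\delta_x+\delta_{-x}-\delta_{x+2}-\delta_{-x-2})$ if $x\in\IN$. Define
\[
\rho=\sum N(x,y)\,e_x\otimes e_y,\qquad\text{so that}\qquad|\eta|^2Z=\int q^{x^2/4}\bar q^{\,y^2/4}\,d\rho .
\]
Let $\nu$ be the probability measure on $T$, invariant under the sign changes, such that $\int_Tf\,d\nu=\int_\Gamma f\,dg$ for all class functions $f$ on $G$.

\begin{lemma}\label{rho}\hfill
\begin{enumerate}
\item[(i)] $\rho=\rho^\natural$ has masses in $\frac14\IZ$ and locally finite support, on which $Q$ is integral.
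\item[(ii)] $\rho(x,y)\geq0$ unless $x$ or $y$ is an integer of modulus at least 2.
\item[(iii)] $|\rho|$ has polynomial growth, and $\hat\rho=\rho$.
\item[(iv)] $\rho(k)=\int_Te^{2\pi i\langle v,k\rangle}d\nu(v)$ for $k\in\Lambda_1$. In particular $|\rho(x,y)|\leq1$ for $x,y\in\IZ$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (i) and (ii) follow from the definition.

(iii) Let $\tau=it$. Every character is at least $(1-q)q^{x^2/4}/\eta$. Modular invariance therefore gives, as $t\to0$,
\[
\sum N(x,y)q^{(x^2+y^2)/4}\leq(1-q)^{-2}\,t^{-1}|\eta(i/t)|^2Z(i/t)=O(t^{-3}),
\]
whence polynomial growth. The function $f_\tau=q^{x^2/4}\bar q^{\,y^2/4}$ has Fourier transform $|\tau|^{-1}f_{-1/\tau}$. Modular invariance thus says that $\hat\rho-\rho$ annihilates every $f_\tau$. Differentiating in $\tau$ and $\bar\tau$ at $i$, we see that it annihilates all Hermite functions which are even in $x$ and $y$. Being even itself, it vanishes.

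(iv) The part of $\rho$ on $x,y\in\IZ$ comes from $\B_0$ and is supported on $\Lambda_1$. The partition function of $\B_0=\W^\Gamma$ is the average over $\Gamma$ of the traces in $\W$ with $g$ inserted. For $g=v\in T$, this trace is $|\eta|^{-2}\sum_{k\in\Lambda_1}e^{2\pi i\langle v,k\rangle}f_\tau(k)$.
\end{proof}

\section{Fourier transforms with quantised masses}

Cohen's theorem \cite{Co} states that the indicator function of a subset of a discrete abelian group is a Fourier--Stieltjes transform if, and only if, the subset belongs to the Boolean algebra generated by the cosets of subgroups. The following consequence is essentially due to Meyer \cite{Me}; see also \cite{Ko}. A \emph{lattice} always has rank two.

\begin{lemma}\label{meyer}
Let $\mu$ be a translation bounded pure point measure on $\IR^2$. Assume that $\hat\mu$ is a measure with locally finite support and masses in $\frac1M\IZ$. Then $\mu$ is a finite sum $\sum p_i\delta_{L_i}$, where the $L_i$ are pairwise incommensurable lattices and the $p_i$ are finite linear combinations of characters of $\IR^2$.
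\end{lemma}
\begin{proof}
Choose $\varphi$ with $\hat\varphi\in C_c^\infty$ and $\hat\varphi(0)=1$. The measures $\epsilon^2\varphi(\epsilon k)\mu$ have bounded total variation. As $\epsilon\to0$, their Fourier transforms converge pointwise to the function $f(k)=\hat\mu(k)$. Thus $f$ is the transform of a measure on the Bohr compactification of $\IR^2$. It is bounded, so it takes finitely many values, and the indicator of each level set is a polynomial in $f$. By Cohen's theorem, $f$ is a finite sum $\sum c_j1_{a_j+G_j}$, where the $G_j$ are subgroups of $\IR^2$. Passing to subgroups of finite index and collecting terms, we may assume that the cosets are distinct, that $c_j\neq0$, and that any two $G_j$ are equal or incommensurable.

We claim that all $G_j$ are discrete. It suffices to treat a $G_j$ which is maximal for inclusion up to finite index. The other cosets then meet $a_j+G_j$ in finitely many, say $m$, cosets of subgroups of infinite index. On the complement $E$ of these in $a_j+G_j$ we have $f=c_j$, so $E$ is locally finite. A group is never a finite union of cosets of infinite index. We can therefore choose $t_0,\dots,t_m\in G_j$ pairwise incongruent modulo each of the $m$ subgroups. For any $k\in a_j+G_j$, one of the points $k+t_l$ lies in $E$. Hence $G_j$ is locally finite, as claimed.

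Now apply Poisson summation. A coset of rank two contributes to $\mu$ a character times the counting measure of the dual lattice. The cosets of smaller rank contribute measures without atoms, whose sum vanishes since $\mu$ is pure point. Finally, merge commensurable lattices.
\end{proof}

Let $\P$ be the span of the measures $\delta_{a+L}$, where $L$ is a lattice and $a\in\IQ L$. Its elements are translation bounded, and $\P$ is stable under the Fourier transform.

\begin{lemma}\label{periodic}
Let $\mu=\sum p_i\delta_{L_i}$ be as above, and $s$ a finite linear combination of characters. If $\mu(k)\in\frac14s(k)\IZ$ for all $k$, then $\mu=s\lambda$ with $\lambda\in\P$.
\end{lemma}
\begin{proof}
Fix $i$. The characters occurring in $p_i$ and $s$ map $L_i$ onto a dense subgroup of a compact abelian Lie group $K$, on which $p_i$ and $s$ are real--analytic. We have $\mu=p_i$ on $L_i$ away from finitely many lines. The remaining points include arbitrarily large boxes, and so are still dense in $K$. Hence $p_i/s$ takes values in $\frac14\IZ$ where $s\neq0$, and $p_i$ vanishes on any component of $K$ on which $s$ does. By analyticity, $p_i$ is a constant multiple of $s$ on each component. These constants define a periodic function on $L_i$.
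\end{proof}

\section{Periodicity of the spectrum}

\begin{proposition}\label{inP}
The measure $\rho$ belongs to $\P$.
\end{proposition}
\begin{proof}
Fix a Schwartz function $\varphi\geq0$ which is at least 1 on the unit disc and whose Fourier transform has compact support. If $\hat\mu$ is a measure with locally finite support, then $\mu*\varphi$ is a finite sum of characters and so is bounded. Such a real measure $\mu$ is therefore translation bounded as soon as its negative part is.

\emph{1st step.} Let $s=\sin^2(\pi x)\sin^2(\pi y)$. By lemma \ref{rho}, $s\rho\geq0$. If $X$ and $Y$ denote translation by 2 in $x$ and in $y$, then
\[
\widehat{s\rho}=\tfrac1{16}(2-X-X^{-1})(2-Y-Y^{-1})\rho ,
\]
which has locally finite support and masses in $\frac1{64}\IZ$. Lemmas \ref{meyer} and \ref{periodic} give $\lambda\in\P$ with $s\rho=s\lambda$.

\emph{2nd step.} The measure $\rho-\lambda$ is supported on the lines $x\in\IZ$ and $y\in\IZ$. It is thus annihilated by $(1-e^{2\pi ix})(1-e^{2\pi iy})$, and Fourier transformation gives
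\begin{equation}\label{rect}
(1-X)(1-Y)(\rho-\hat\lambda)=0 .
\end{equation}
Let $(x,y)$ lie in the support of $\rho$, with $x\in\IZ$ and $y\notin\IZ$. Since $Q$ is integral there, $y^2\in\IZ$. So $y$ and $(y+2)^2$ are irrational, and $\rho(x',y+2)=0$ for all $x'\in\IZ$. Let $x_0\in\{0,1\}$ have the parity of $x$. Summing \eqref{rect} between $x_0$ and $x$ gives
\[
\rho(x,y)=\rho(x_0,y)+\hat\lambda(x,y)-\hat\lambda(x_0,y)-\hat\lambda(x,y+2)+\hat\lambda(x_0,y+2).
\]
Here $\rho(x_0,y)\geq0$. The other four terms, as functions of $(x,y)\in\IZ\times\IR$, define translation bounded measures. Thus the negative part of $\rho$ is translation bounded on this set. The same holds with $x$ and $y$ exchanged. It holds at the points $x,y\in\IZ$ by lemma \ref{rho}(iv), and $\rho\geq0$ everywhere else. Hence $\rho$ is translation bounded.

\emph{3rd step.} Apply lemma \ref{meyer} to $\rho$ itself, and then lemma \ref{periodic} with $s=1$.
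\end{proof}

\section{Identification of the lattices}

The last step of the next proof is a known description of invariants of the Weil representation; see \cite{ES}.

\begin{theorem}\label{combination}
There are finitely many real numbers $c_r$ with $\rho=\sum_{r>0}c_r\delta_{\Lambda_r}$. The part $\irr$ of this sum with $r$ irrational is a positive measure of density $c_\infty=\sum_{r\notin\IQ}c_r$, and it vanishes if $c_\infty=0$.
\end{theorem}
\begin{proof}
Write $\rho=\sum_V\rho_V$. Here $V$ runs over rational spans of lattices, and $\rho_V$ is a periodic function on a lattice in $V$. Two distinct $V$ meet in at most a line. A periodic function is determined by its values off finitely many lines, so the decomposition is unique.

Fix $V$ with $\rho_V\neq0$. On a coset where $\rho_V$ is a non--zero constant, $Q$ is integral away from finitely many lines. Being a quadratic polynomial, it is integral on the whole coset. In particular $Q$ is rational on $V$, so the dual of a lattice in $V$ lies in $V$. By uniqueness, $\hat\rho_V=\rho_V$. Let $L$ be the lattice generated by the support of $\rho_V$. Then $\rho_V$ is $L^*$--periodic, and so $L^*\subset L$.

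Suppose that $Q$ is anisotropic on $V$. It is then a multiple of the norm form of a quadratic field. Let $p$ be a prime ramified in this field. The completion at $p$ is a field, so the vectors of $V\otimes\IQ_p$ with $Q\in\IZ_p$ form a $\IZ_p$--module. Hence $Q$ is integral on $L_p=L\otimes\IZ_p$, and $L_p\subset L_p^*\subset L_p$. The discriminant of $Q$ on $L_p$ is therefore a unit, which contradicts the ramification of $p$.

Thus $V=\IQ\Lambda_r$ for some $r$. Rescaling $n$ and $w$ inversely, we may assume that $r=1$. Let $\Phi[m,w]$ be the Fourier transform of $\rho_V$ in the variable $n$ alone. It is a periodic function on a rational lattice. The identities $e^{2\pi inw}\rho_V=\rho_V$ and $\hat\rho_V=\rho_V$ become
\[
\Phi[m,w]=\Phi[m-w,w],\qquad\Phi[m,w]=\Phi[w,-m].
\]
So $\Phi$ is an $\mathrm{SL}_2(\IZ)$--invariant function on $(M^{-1}\IZ/M\IZ)^2$ for some $M$. It depends only on the order of its argument, and is therefore a combination of the indicators of the lattices $t\IZ^2$, $t\in\IQ_{>0}$. These are, up to a factor, the partial transforms of the $\delta_{\Lambda_t}$. This proves the first claim.

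If $r$ is irrational, each of the sets $x\in\IQ$ and $y\in\IQ$ meets $V=\IQ\Lambda_r$ in at most a line. Hence $\rho_V=\rho\geq0$ on $V$ away from finitely many lines, and $\rho_V\geq0$ by periodicity. Each $\Lambda_r$ has density 1, and a non--zero positive periodic measure has positive density.
\end{proof}

\chapter{Classification of theories}

Throughout this chapter $\B$ is a theory and $\B_0=\W^\Gamma$ is its degenerate subnet. In section 1 we find the possible groups $\Gamma$. In section 2 we treat those of dihedral type by fusing with a simple current, and in section 3 the polyhedral ones by means of discontinuous loops. Section 4 completes the classification.

\section{The group $\Gamma$}

For $r=p/q$ in lowest terms, let $D_r\subset T$ be the image of $\Lambda_r$. It is the cyclic group of order $pq$ formed by the elements $[a/p,b/q]$, and its annihilator is $\Lambda_r\cap\Lambda_1$. For irrational $r$ we have $\Lambda_r\cap\Lambda_1=0$. Write $h_K$ for the Haar probability measure of a group $K$. Lemma \ref{rho}(iv) and theorem \ref{combination} give
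\begin{equation}\label{nu}
\nu=c_\infty h_T+\sum_{r\in\IQ}c_r\,h_{D_r}.
\end{equation}
The $D_r$ are distinct cyclic groups, so the measures on the right are linearly independent. Thus $\Gamma$ determines $c_\infty$ and all $c_r$ with $r\in\IQ$.

\begin{proposition}\label{groups}
After conjugating $\Gamma$ in $G$, one of the following holds.
\begin{enumerate}
\item[(a)] $\Gamma\subset T$.
\item[(b)] $\Gamma_+=\Gamma\cap T$ has index two, the other elements of $\Gamma$ reverse both currents, and
\[
\rho=\rho_*+\delta_{\Lambda_2}^\natural-\hf\delta_{\Lambda_1}.
\]
Either $\Gamma_+=D_r$ with $r\neq1$ and $\rho_*=\hf\delta_{\Lambda_r}^\natural$, or $\Gamma_+=T$ and $\rho_*=\irr$ has density $\hf$.
\item[(c)] $\Gamma$ is the tetrahedral, octahedral or icosahedral subgroup of the diagonal $\SO_3$, and $\rho=\hf(\delta_{\Lambda_2}+\delta_{\Lambda_3}+\delta_{\Lambda_m}-\delta_{\Lambda_1})^\natural$ with $m=3,4,5$ respectively.
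\end{enumerate}
\end{proposition}
\begin{proof}
Let $\Gamma_L,\Gamma_R\subset\SO_3$ be the two projections of $\Gamma$. If $\Gamma_L=\SO_3$, the distribution of $x$ modulo 1 under $\nu$ has density $2\sin^2\pi x$. By \eqref{nu}, however, this distribution consists of atoms and a constant density. So $\Gamma_L\neq\SO_3$, and likewise $\Gamma_R\neq\SO_3$. The identity component of $\Gamma$ is therefore a torus.

By \eqref{nu}, $\nu$ has no continuous part supported on circles. Hence this torus is trivial or maximal. If it is $T$, the same observation excludes a coset of $T$ which reverses only one current. Then $\Gamma=T$, or $\Gamma$ is as in (b).

Now let $\Gamma$ be finite. By \eqref{nu}, each element is conjugate to some $[n,w]$ in which $n$ and $w$ have coprime denominators. An element of either factor $\SU_2$ has $n=\pm w$, so $\Gamma$ meets both factors trivially. Thus $\Gamma\cong\Gamma_L\cong\Gamma_R$ is cyclic, dihedral or polyhedral. A cyclic group gives (a). A dihedral group has a non--trivial cyclic subgroup of index two. This is conjugate to some $D_r$, and the other elements reverse its axis in both projections, as in (b). In a polyhedral group every element has prime power order, so $n$ or $w$ is an integer. Its two components in $\SU_2$ then have equal traces. The two representations of the preimage of $\Gamma$ in $\SU_2\times\SU_2$ are therefore equivalent, and $\Gamma$ is conjugate into the diagonal.

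It remains to compute $\nu$. In case (b) the elements outside $T$ are conjugate to $[\hf,0]$, so $\nu=(\hf h_{\Gamma_+}+h_{D_2}-\hf h_{D_1})^\natural$. In case (c) the poles of the rotations form three orbits, with stabilisers of orders $2,3,m$. Each non--trivial rotation has two poles, so $\nu=\hf(h_{D_2}+h_{D_3}+h_{D_m}-h_{D_1})^\natural$. The formulae for $\rho$ follow from \eqref{nu} and theorem \ref{combination}.
\end{proof}

\section{Fusion with a simple current}

Assume case (b), and set $\W_+=\W^{\Gamma_+}\supset\U$. The group $\Gamma/\Gamma_+$ acts on $\W_+$ by an involution with fixed points $\B_0$. For each interval $I$, let $\psi_I$ be the sign of the left current smeared with a non--zero real function supported in $I$. It is an odd self--adjoint unitary, and $\Ad\psi_I$ restricts to a localised automorphism $j$ of $\B_0$.

Although $\psi_I$ does not belong to $\B$, the product $\psi_I\psi_J$ belongs to $\B_0(K)$ for any interval $K\supset I\cup J$. Remove a point from the circle, use intervals of the resulting line, and fix one such interval $I_0$. For $b\in\B(I)$, define
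\[
g(b)=\Ad(\psi_{I_-}\psi_{I_+})\,b,\qquad\alpha(b)=\Ad(\psi_{I_0}\psi_{I_+})\,b .
\]
Here $I_-$ lies to the left of $I$ and $I_+$ to the right of $I$; in the second formula $I_+$ also lies to the right of $I_0$. By locality, neither map changes when $I_\pm$ are moved, or when $\psi_{I_\pm}$ are replaced by other odd unitaries. The map $\alpha$ is the usual extension of a sector through its charge transporters \cite{LR,CDR}, and needs no finiteness of the index.

\begin{lemma}\label{gauge}\hfill
\begin{enumerate}
\item[(i)] $g$ is an automorphism of the net $\B$ which fixes $\B_0$, and $g^2=1$.
\item[(ii)] Every $\H_x\otimes\H_y$ on which $g=-1$ has $x\in\hf+\IN$.
\item[(iii)] $\B^g\cong\C_L^\theta$, where $L$ contains the charges of $\W_+$ and $\theta$ is an involution reversing both currents. The odd part of $\C_L$ is the sector $\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Taking $I_\pm$ small and close to $I$ shows that $g$ preserves $\B(I)$. Clearly $g^2=1$, and $g$ fixes $\B_0$. The intervals $I_\pm$ can be joined through either side of the circle, so $\psi_{I_-}\psi_{I_+}$ defines two operators on $\H$. Their product $M$ is the monodromy of $j$ with $\H$. They coincide on the vacuum space of $\B_0$, so $M\Omega=\Omega$. One of them commutes with $\B(I)$, so $Mb\Omega=g(b)\Omega$. Hence $M$ is independent of all choices and commutes with $\A$. By covariance it implements an automorphism of the net.

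(ii) Let $\H^-$ be the subspace on which $M=-1$. On the line, $\W_+=\B_0\rtimes_j\IZ_2$ acts on $\H^-\oplus(j\boxtimes\H^-)$, with $\psi_{I_0}$ exchanging the summands. Transporting $\psi_{I_0}$ once round the circle multiplies it by $M=-1$. This is thus a twisted representation of $\W_+$, and in particular of the left current. Apply lemma \ref{svn}.

(iii) The map $\alpha$ is an involution which commutes with $g$ and extends $j$. It is trivial to the left of $I_0$, and equal to $g$ to the right of $I_0$. It therefore restricts to a localised automorphism of $\B^g$, transported to $J$ by $\psi_J\psi_{I_0}$. If $J\cap I_0=\emptyset$, this unitary is fixed by $\alpha$, so the statistics operator is 1. Moreover $\alpha$ is not inner. Otherwise $j$ would occur in $\H$, whereas $j$ is a sum of degenerate representations and the degenerate part of $\H$ is the vacuum space of $\B_0$.

The crossed product $\B^g\rtimes_\alpha\IZ_2$ is thus a net \cite{LR}. It contains $\B_0\rtimes_j\IZ_2=\W_+\supset\U$. The dual involution $\theta$ reverses the currents and has fixed points $\B^g$. Since $L_0+\bar L_0$ has discrete spectrum on the $\theta$--fixed subspace, the set of charges is discrete. Apply proposition \ref{lattice}.
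\end{proof}

\begin{proposition}\label{dihedral}
In case (b), $\B$ is an orbifold of $\C_r$ by the reflection for some $r>1$, and $Z=\hf(Z_r+2Z_2-Z_1)$. The net is determined by $r$.
\end{proposition}
\begin{proof}
Only the neutral sector contributes to the trace of $\theta$. So the spectral measure of $\C_L^\theta$ is $\hf\delta_L^\natural+\hf\varepsilon$, where $\varepsilon$ has mass $(-1)^{a+b}$ at $(x,y)=(2a,2b)$, $a,b\in\IZ$. By inspection, $\delta_{\Lambda_2}^\natural-\hf\delta_{\Lambda_1}=\hf\varepsilon$ away from the set $S=\{x\in\hf+\IZ\}$. Lemma \ref{gauge} and proposition \ref{groups} thus give
\begin{equation}\label{compare}
\hf\delta_L^\natural=\rho_*\quad\text{outside }S .
\end{equation}
An even lattice has density at most 1, with equality only if it is self--dual. We show that equality holds for $L$.

If $\Gamma_+=T$, the restriction of $\irr$ to $S$ has density zero. By \eqref{compare}, $L$ has density at least 1. So $L=\Lambda_r$ with $r$ irrational, and $\rho_*=\hf\delta_L^\natural$.

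Let $\Gamma_+=D_r$, $r=p/q$. Then $L$ contains $\Lambda_r\cap\Lambda_1$ with an index $e$ dividing $pq$. At most one of the $pq$ cosets of $\Lambda_r\cap\Lambda_1$ in $\Lambda_r$ meets $S$, so \eqref{compare} gives $e\geq pq-1$. Hence $e=pq$ if $pq>2$.

If $pq=2$, then $\Gamma=\IZ_2\times\IZ_2$, and there are three choices of $\Gamma_+$. They give three involutions with $g_1g_2=g_3$, because the product of odd unitaries for the first two is an odd unitary for the third. Here $N(\hf,\hf)=3$, so some $g_i$ fixes a non--zero primary vector with $x=y=\hf$. Make this choice of $\Gamma_+$. Then $L\not\subset\Lambda_1$, and again $e=pq$.

So $L$ is self--dual, and restricting \eqref{compare} to $\Lambda_1$ shows that it is $\Lambda_r$ or $\Lambda_{1/r}$. In all cases $Z$ is as stated. It differs from the partition function of $\C_r^\theta$, so $g\neq1$. Thus $\B=\C_r^\theta\rtimes_\beta\IZ_2$, where the localised automorphism $\beta$ has statistics phase 1 and monodromy $-1$ with $\alpha$. In particular $\beta\neq\alpha$, and $\B$ is an orbifold.

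We turn to uniqueness. Two choices of $\theta$ differ by a character $t$ of $\Lambda_r$, and so are conjugate by a square root of $t$. Let $\beta'$ be a second automorphism with the above properties. Then $\gamma=\beta'\beta^{-1}$ has trivial monodromy with $\alpha$, so $\gamma\oplus\alpha\gamma$ extends to a representation of $\C_r$. Its charges have trivial monodromy with $\Lambda_r$, and hence lie in $\Lambda_r^*=\Lambda_r$. Applying some $u_k$, we find in it the vacuum representation of $\U$. By uniqueness of the expectation $\C_r(I)\to\U(I)$, this generates the vacuum representation of $\C_r$. Thus $\gamma$ is equivalent to 1 or to $\alpha$. The second case would give $\beta'$ the statistics phase $-1$. So $\beta'\cong\beta$, and the crossed products are isomorphic because $H^2(\IZ_2,\mathbb T)=0$.
\end{proof}

\section{The polyhedral theories}

\begin{proposition}\label{poly}
In case (c), $\B$ is an orbifold of $\W$ by $\Gamma$. The net is determined by $\Gamma$.
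\end{proposition}
\begin{proof}
We recall the relevant part of rational orbifold theory. The fixed points of $\Gamma$ in the level 1 net of $L\SU_2$ are completely rational \cite{X1}, and two copies of this net lie in $\W^\Gamma$. The local extensions of $\W^\Gamma$ therefore have finite index, and correspond to the connected commutative Q--systems in its representation category \cite{KL,BKL}. Since $\W$ has only the vacuum sector, this category is the centre of $\mathrm{Vec}_\Gamma^\omega$ for some 3--cocycle $\omega$ \cite{Mu,DGNO}. For each $v\in\Gamma$, $\W$ has a unique irreducible $v$--twisted representation $\mathcal K_v$. The sectors of $\W^\Gamma$ of class $v$ are the multiplicity spaces for the projective action of the centraliser of $v$ on $\mathcal K_v$. If $v\in T$, we obtain $\mathcal K_v$ by conjugating the vacuum representation with a discontinuous loop in $T$. Its charges form the coset $\pm v+\Lambda_1$.

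Let $R=\bigoplus_{v\in\Gamma}R_v$ be the Q--system of $\B$. The sectors of class 1 are degenerate, so $R_1=\IC$. For such an algebra each $R_v$ has dimension at most one, and the support is a normal subgroup. Those with full support are the twisted group algebras given by trivialisations of $\omega$, so there are at most $|H^2(\Gamma,\mathbb T)|=2$ of them \cite{DS}.

By proposition \ref{groups}, $\H$ contains a primary vector with $x=y=1/m$. The support of $R$ therefore contains a rotation of order $m$. Its conjugates generate $\Gamma$, so $R$ has full support and $\B$ is an orbifold.

It remains to show that the two possible algebras give the same net. The central element $z=[\hf,\hf]$ of $G$ acts on $\W^\Gamma$. Composing the inclusion $\W^\Gamma\subset\B$ with $z$ gives a Q--system $z^*R$ which defines the same net $\B$. We claim that $z^*R\not\cong R$.

Take $v\in\Gamma$ of order two, and conjugate it into $T$. Some element $u\in\Gamma$ commutes with $v$ and reverses its axis. On $\mathcal K_v$, the automorphism $z$ is implemented by $e^{\pi ix}$, where the left charge $x$ lies in $\hf+\IZ$. A unitary implementing $u$ reverses $x$, and so anticommutes with $e^{\pi ix}$. Hence $z$ changes the one--dimensional projective representation $R_v$ of the centraliser by a character which is $-1$ on $u$. This proves the claim, and $R$ and $z^*R$ exhaust the possibilities.
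\end{proof}

{\sc Remark.} The last step is a mechanism familiar to physicists, by which a mixed anomaly absorbs discrete torsion. See \cite{TW} for the symmetries of these theories.

\section{Main results}

\begin{theorem}
Every theory is a circle theory $\C_r$ with $r\geq1$, the orbifold of $\C_r$ by the reflection with $r>1$, or one of the three polyhedral orbifolds of $\C_1$. Its partition function is the one given in the introduction, and determines it up to isomorphism.
\end{theorem}
\begin{proof}
We apply proposition \ref{groups}. In case (a), $\B\supset\W^T=\U$, so $\B\cong\C_L$ by proposition \ref{lattice}. Then $\rho=\delta_L^\natural$ has density $\hat\rho(0)=\rho(0)=1$, and $L=\Lambda_r$ for some $r$. Cases (b) and (c) are propositions \ref{dihedral} and \ref{poly}.

The functions $Z_r$, $r\geq1$, are linearly independent, since the lowest non--trivial scalar term of $|\eta|^2Z_r$ has $x=y=1/r$. The partition functions on the list are therefore distinct. In each case we have shown that there is at most one net with the given partition function.
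\end{proof}

\chapter*{Concluding remarks}
\setcounter{section}{0}

\section{Other formulations}
We have proved that Ginsparg's list is complete and has no repetitions; we have not reconstructed the classical models which appear on it. Chapter II uses the net only through the Virasoro decomposition of its Hilbert space and the boundedness of $\rho$ at the points $x,y\in\IZ$. Theorem \ref{combination} therefore holds in any axiomatic framework in which this bound can be proved.

\section{Continuous spectrum}
Discreteness of the spectrum is essential, since it quantises the masses to which Cohen's theorem is applied. Our arguments say nothing about theories with continuous spectrum, such as the uncompactified boson, or about nets whose partition function is not modular invariant.

\end{document}
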